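\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,booktabs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ball}{\mathbb B}
\newcommand{\LL}{\mathcal L}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\def\d{\,\mathrm{d}}

\title{A sharp isoperimetric inequality on bounded symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

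\begin{document}
\begin{abstract}
We solve the isoperimetric problem for the Kobayashi metric, at every volume, on every irreducible bounded symmetric domain other than the balls of $p\times q$ matrices with $2\le p\le q-2$. In real dimension $n$, and with a suitable normalization of the invariant volume,
\[
 \Per(E)\ge n\vol(E)^{(n-1)/n}\bigl(1+\vol(E)^{2/n}\bigr)^{1/2},
\]
with equality only for Kobayashi balls. This identifies the isoperimetric regions in symmetric spaces of arbitrarily large rank. As an application, we obtain the exact form of the nonabelian Brunn--Minkowski inequality in the corresponding simple Lie groups when one factor is a ball.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a connected noncompact simple Lie group with finite center, let $\mu_G$ be a Haar measure, and let $n$ be the dimension of the symmetric space $G/K$. The nonabelian Brunn--Minkowski inequality states that
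\begin{equation}\label{eq:BM}
 \mu_G(XY)^{1/n}\ge\mu_G(X)^{1/n}+\mu_G(Y)^{1/n}
\end{equation}
for compact $X,Y\subseteq G$ of positive measure. It is due to Jing, Tran, and Zhang \cite{JTZ}, and Jing and Tran \cite{JT} have now established its general form for all locally compact groups. By taking $Y$ to be the lift of a small ball, they deduce that $G/K$ satisfies the Euclidean isoperimetric inequality. The latter has since been obtained for all Cartan--Hadamard manifolds \cite{OpenAI,ADNR}.

These inequalities are sharp in the limit of small sets. As is pointed out in \cite[Section~9]{JT}, they leave open which sets are optimal at a given volume, and what the optimal value is. In real hyperbolic space the answer is a classical theorem of Schmidt \cite{Schmidt}: balls are optimal. The same assertion for the other spaces of rank one is the Gromov--Ros conjecture, recently proved by Kalaj \cite{Kalaj}. To our knowledge, the problem has not been solved on any irreducible symmetric space of noncompact type and higher rank, for any invariant metric. Such a space has no hyperplane reflections, and its isotropy group is not transitive on spheres.

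Here we solve the problem for the Kobayashi metric on Hermitian symmetric spaces. Realize $G/K$ as a bounded symmetric domain $\Omega$, the open unit ball of the spectral norm on a complex vector space $V$. The Kobayashi metric is the invariant Finsler metric which agrees with this norm at the origin. In rank one it is the complex hyperbolic metric. Its ball of radius $R$ about the origin is $\Ball_R=(\tanh R)\overline\Omega$, and the invariant volume can be normalized so that
\begin{equation}\label{eq:ballvol}
 \vol(\Ball_R)=\sinh^nR\qquad\text{for all }R>0.
\end{equation}
We write $\Per$ for the associated perimeter, defined in \eqref{eq:per}. For a smooth relatively compact set, it is the initial rate of growth of the volume of its Kobayashi neighborhoods.

We call an irreducible domain \emph{admissible} if it is not the ball of complex $p\times q$ matrices with $2\le p\le q-2$. Equivalently, the Lie algebra of $G$ is one of
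\begin{equation}\label{eq:list}
\begin{gathered}
 \mathfrak{sp}_{2r}(\R),\quad \mathfrak{so}^*(2k),\quad \mathfrak{so}(2,k),\quad
 \mathfrak e_{6(-14)},\quad \mathfrak e_{7(-25)},\\
 \mathfrak{su}(p,p),\quad \mathfrak{su}(p,p+1),\quad \mathfrak{su}(1,q).
\end{gathered}
\end{equation}
All irreducible domains of tube type and both exceptional domains are admissible.

\begin{theorem}\label{thm:main}
Suppose $\Omega$ is an admissible domain of real dimension $n$. Then every measurable $E\subseteq\Omega$ of finite positive volume satisfies
\begin{equation}\label{eq:main}
 \Per(E)\ge n\vol(E)^{(n-1)/n}\bigl(1+\vol(E)^{2/n}\bigr)^{1/2}.
\end{equation}
Equality holds if and only if $E$ is a Kobayashi ball up to a null set.
\end{theorem}

The profile depends only on the dimension, and not on the rank or the root system. For $\mathfrak{su}(1,q)$ we recover the complex case of Kalaj's theorem, which is not used in the proof.

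Theorem~\ref{thm:main} supplies the curvature terms missing from \eqref{eq:BM}. Let $\pi:G\to\Omega$ be the orbit map of the origin, and normalize $\mu_G$ so that $\pi_*\mu_G=\vol$.

\begin{theorem}\label{thm:group}
Suppose $G$ is a connected simple Lie group with finite center whose Lie algebra is in \eqref{eq:list}. Let $Y=\pi^{-1}(\Ball_R)$ with $R>0$. Then every compact $X\subseteq G$ of positive measure satisfies
\[
 \mu_G(XY)^{1/n}\ge\mu_G(X)^{1/n}\sqrt{1+\mu_G(Y)^{2/n}}
 +\mu_G(Y)^{1/n}\sqrt{1+\mu_G(X)^{2/n}}.
\]
Equality is attained for all values of $\mu_G(X)$ and $R$.
\end{theorem}

For $G=\mathrm{Sp}_{2r}(\R)$, the set $Y$ consists of the symplectic matrices of operator norm at most $e^R$.

The results have three limitations. They do not solve the isoperimetric problem for the Riemannian metric in higher rank. In Theorem~\ref{thm:group} only one of the two factors is arbitrary. Finally, we do not know whether \eqref{eq:main} holds for the excluded matrix balls. Admissibility is used only in Lemma~\ref{lem:HS}, which fails for them.

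\subsection*{Overview of the proof}
We place a minimizer $E$ so that a suitable barycenter is at the origin, and sum the second variation of its perimeter over a finite family of deformations. This scheme has a long history. The centering goes back to Hersch \cite{Hersch} and the summation to Lawson and Simons \cite{LS}. Frank and Lieb \cite{FL} combined the two to find sharp constants on the Heisenberg group. The closest earlier work is \cite{Kalaj}, which proves in rank one that the normal of a minimizer is radial almost everywhere.

In higher rank the perimeter integrand is a trace norm. It has corners at the covectors of rank one, and these are exactly the normals of balls. A general deformation therefore has a cost of first order. We avoid this by using the Euclidean translations of $V$. They do not preserve $\Omega$, but they do preserve the rank of covectors. If $e^\psi$ is the density of the invariant volume, we use the maps
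\[
 z\longmapsto z\pm ta-\frac{t^2}{2n}\nabla\psi(z),
\]
where $a$ runs over an orthonormal basis. On average they preserve volume to second order. The main computation, Proposition~\ref{prop:pointwise}, shows that on average they do not increase perimeter to second order. Its equality case shows that every centered minimizer is circular, and in most types that it is $K$-invariant.

In higher rank, even $K$-invariance leaves an infinite dimensional family of candidates. To single out the ball, we use the fact that the symmetry holds for \emph{all} centered minimizers. A penalization argument then shows that an infinitesimal translation moves $E$ in the same way as an infinitesimal automorphism of $\Omega$. The differences of these vector fields are tangent to $\partial E$, and there are enough of them to determine $E$. This step is modeled on Bony's strong maximum principle \cite{Bony} and on the selection principle of Cicalese and Leonardi \cite{CL}.

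\subsection*{Organization}
Section~2 collects the facts we need about Jordan triples and perimeter. Section~3 proves the pointwise inequality, and Section~4 applies it to minimizers. Section~5 shows that minimizers are balls, and Section~6 deduces Theorem~\ref{thm:main}. Section~7 contains Theorem~\ref{thm:group} and other applications. One computation depends on the classification, and it is done in Appendix~\ref{app}.

\section{Preliminaries}

Throughout, $\Omega\subset V$ is an irreducible bounded symmetric domain of rank $r$ and genus $g$ in its Harish-Chandra realization. Until Section~7, $G$ is the identity component of its automorphism group, and $K$ is the stabilizer of the origin.

\subsection{The Jordan triple}
The space $V$ carries a triple product $\{x,y,z\}$, which is symmetric and linear in $x,z$ and antilinear in $y$. For matrices it is $xy^*z+zy^*x$. Put
\[
 D(x,y)z=\{x,y,z\},\qquad Q(x)y=\tfrac12\{x,y,x\},\qquad
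 B(z)=1-D(z,z)+Q(z)^2.
\]
We use the Hermitian product $(x|y)=g^{-1}\tr D(x,y)$, its norm $|\cdot|$, and its real part $\ip{\cdot}{\cdot}$. Gradients, Laplacians, and normals refer to this Euclidean structure. We have
\[
 D(x,y)^*=D(y,x),\qquad (Q(x)y|w)=(Q(x)w|y).
\]
A tripotent is an element $c$ with $Q(c)c=c$, and then $Q(c)$ is a contraction. An element has \emph{rank one} if it is a nonzero multiple of a minimal tripotent. The following facts are standard; see \cite{Loos,Roos}.

\begin{fact}\label{fact:jordan}\leavevmode
\begin{enumerate}[(1)]
\item Every $z\in V$ can be written as $\sum_{i=1}^rz_ie_i$, where $z_1\ge\dots\ge z_r\ge0$ and the $e_i$ are orthogonal minimal tripotents. The spectral norm is $\|z\|=z_1$, its dual norm is $\|z\|_1=\sum z_i$, and $|z|^2=\sum z_i^2$.
\item The $e_i$ determine an orthogonal decomposition $V=\bigoplus_{0\le i\le j\le r}V_{ij}$, with $V_{00}=0$ and $V_{ii}=\C e_i$ for $i\ge1$. Let $y=\sum y_ie_i$ with real $y_i$, and put $y_0=0$. On $V_{ij}$ we have
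\[
 D(y,y)=y_i^2+y_j^2,\qquad Q(y)=y_iy_jC_{ij},\qquad B(y)=(1-y_i^2)(1-y_j^2),
\]
where $C_{ij}$ is an antilinear isometric involution independent of $y$.
\item For a minimal tripotent $e$, the eigenspaces of $D(e,e)$ give a decomposition $V=V_2(e)\oplus V_1(e)\oplus V_0(e)$, with $V_2=\C e$ and $\dim_\C V_1=g-2$. They satisfy
\[
 \{V_i,V_j,V_k\}\subseteq V_{i-j+k},\qquad D(V_0,e)=D(e,V_0)=0.
\]
If $\|\xi\|\le1$ and $\ip\xi e=1$, then $\xi=e+\xi_0$ with $\xi_0\in V_0(e)$ and $\|\xi_0\|\le1$.
\item The group $K$ is unitary and irreducible on $V$, and $\mathfrak k e\subseteq i\R e\oplus V_1(e)$. The operators $D(x,y)$ span $\mathfrak k_\C$. The group $K_\C$ preserves rank and contains all real powers of $B(z)$ for $z\in\Omega$. For $\ell\in K_\C$ we have $Q(\ell z)=\ell Q(z)\ell^*$.
\item The Lie algebra of $G$ is the sum of $\mathfrak k$ and the space of vector fields
\[
 X_b(z)=b-Q(z)b,\qquad b\in V.
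\]
Its complexification $\mathfrak g_\C$ is the sum of the constant fields, $\mathfrak k_\C$, and the commuting fields $Q(z)b$. Each $z\in\Omega$ is the image of $0$ under an element of $G$ whose derivative at $0$ is $B(z)^{1/2}$. Moreover $\det B(z)=\prod(1-z_i^2)^g$.
\item The quasi-inverse $\zeta(z)=\sum z_i(1-z_i^2)^{-1}e_i$ is smooth on $\Omega$, with differential
\[
 B(z)^{-1}+Q(\zeta(z))=B(z)^{-1}(1+Q(z)).
\]
\end{enumerate}
\end{fact}

\subsection{Volume and perimeter}
The invariant volume is $m(z)\d z$, where $m$ is a constant multiple of $\det B(z)^{-1}$. With $\psi=\log m$, we have
\begin{equation}\label{eq:psi}
 \nabla\psi=2g\zeta,\qquad \nabla^2\psi=2g\bigl(B^{-1}+Q(\zeta)\bigr).
\end{equation}
Let $\mathsf a,\mathsf b$ be the characteristic multiplicities of $\Omega$, so that $g=2+\mathsf a(r-1)+\mathsf b$. In polar coordinates with $u_i=z_i^2/(1-z_i^2)$, the radial part of the volume is a multiple of $\prod u_i^{\mathsf b}\prod_{i<j}|u_i-u_j|^{\mathsf a}\d u$. This measure is homogeneous of degree $n/2$, and $\Ball_R=\{\max u_i\le\sinh^2R\}$. This justifies \eqref{eq:ballvol}.

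The Kobayashi norm of a vector $v$ at $z$ is $\|B(z)^{-1/2}v\|$. Its dual norm and the perimeter are
\begin{equation}\label{eq:per}
 N(z,\nu)=\|B(z)^{1/2}\nu\|_1,\qquad
 \Per(E)=\int_{\partial^*E}N(z,\nu_E)\,m\d\mathcal H^{n-1}.
\end{equation}
Here $\partial^*E$ is the reduced boundary in $\Omega$ and $\nu_E$ is the outer unit normal. We set $\Per(E)=\infty$ if $E$ is not of locally finite perimeter, and we identify sets which differ by null sets. The functional $\Per$ is $G$-invariant, lower semicontinuous in $L^1_{\mathrm{loc}}$, and comparable to the perimeter of the Bergman metric. We refer to \cite{Maggi} for the basic theory. Differentiating \eqref{eq:ballvol} gives
\[
 \Per(\Ball_R)=I(\vol\Ball_R),\qquad\text{where}\quad I(v)=nv^{(n-1)/n}(1+v^{2/n})^{1/2}.
\]

We need two estimates with unspecified constants.

\begin{fact}\label{fact:rough}
There are $c,C>0$ such that every $E\subseteq\Omega$ of finite volume satisfies
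\begin{enumerate}[(1)]
\item $\Per(E)\ge c\bigl(\vol(E)+\vol(E)^{(n-1)/n}\bigr)$;
\item $\vol(E)\le C\Per(E)\sup_U\vol(E\cap U)^{1/n}$, where $U$ ranges over the Bergman balls of radius one.
\end{enumerate}
\end{fact}

For (1), see \cite[Section~9.2]{JT}. For (2), sum the local Sobolev inequality over a cover by unit balls with bounded overlap, and apply (1).

A set is called \emph{bounded} if it is relatively compact in $\Omega$. A smooth vector field $Y$ is \emph{tangent} to $E$ if $\ip Y{\nu_E}=0$ almost everywhere on $\partial^*E$. This means that $Y\mathbf 1_E=0$ as a distribution. The tangent fields therefore form a real Lie algebra, and their flows preserve $E$.

\section{A differential inequality for the Kobayashi norm}

From now on $\Omega$ is admissible. The \emph{Siegel discs} are the balls of complex symmetric $r\times r$ matrices with $r\ge2$. They will be a borderline case.

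If $\nu$ has rank one, so does $B(z)^{1/2}\nu$. Hence $N(z,\nu)=\ip{B(z)\nu}\nu^{1/2}$, which is smooth in $z$. For such $\nu$ define
\begin{equation}\label{eq:L}
 \LL(z,\nu)=\Delta_zN+\ip{\nabla\psi}{\nabla_zN}+N'\bigl(z,\nu;(\nabla^2\psi)\nu\bigr),
\end{equation}
where $N'(z,\nu;\eta)$ is the right derivative at $\tau=0$ of $N(z,\nu+\tau\eta)$. We will show that $\LL\le0$, using two algebraic lemmas.

\begin{lemma}\label{lem:peirce}
Let $e$ be a minimal tripotent, and let $y=\lambda e+x+x_0$ with $x\in V_1(e)$ and $x_0\in V_0(e)$. Then
\begin{equation}\label{eq:peirce}
 \ip{D(y,y)e}e=2|\lambda|^2+|x|^2,\qquad Q(y)e=\lambda^2e+\lambda x+Q(x)e,
\end{equation}
where $Q(x)e\in V_0(e)$ and $\|Q(x)e\|_1\le|x|^2/2$. Consequently
\begin{align}
 |Q(y)e|&\le\tfrac12\ip{D(y,y)e}e,\label{eq:amgm}\\
 \ip{Q(y)e}\xi&\le\tfrac12\ip{D(y,y)e}e-2(\im\lambda)^2\label{eq:amgm2}
\end{align}
whenever $\|\xi\|\le1$ and $\ip\xi e=1$.
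\end{lemma}

\begin{proof}
We have $(D(y,y)e|e)=(D(e,e)y|y)$, so \eqref{eq:peirce} follows from Fact~\ref{fact:jordan}(3). The spectral decomposition in $V_0(e)$ gives a tripotent $f\in V_0(e)$ with
\[
 \|Q(x)e\|_1=(Q(x)e|f)=\tfrac12\bigl(x\,\big|\,\{e,x,f\}\bigr).
\]
Now $\{e,x,f\}=Q(e+f)x$, and $e+f$ is a tripotent. So the right side is at most $|x|^2/2$. It follows that
\[
 |Q(y)e|^2\le|\lambda|^4+|\lambda|^2|x|^2+|x|^4/4,
\]
which is \eqref{eq:amgm}. Writing $\xi=e+\xi_0$, we get $\ip{Q(y)e}\xi\le\re(\lambda^2)+|x|^2/2$, which is \eqref{eq:amgm2}.
\end{proof}

The next lemma is proved in Appendix~\ref{app}. We write $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm of a complex linear operator on $V$.

\begin{lemma}\label{lem:HS}
Let $e$ be a minimal tripotent and let $x\in V_1(e)$. Then
\[
 \kappa(x):=(g+1)|x|^2-2\|D(x,e)\|_\HS^2+\tfrac12\bigl(|x|^4-4|Q(x)e|^2\bigr)\ge0.
\]
If $\Omega$ is not a Siegel disc, then $\kappa(x)=0$ only for $x=0$.
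\end{lemma}

\begin{proposition}\label{prop:pointwise}
Let $z\in\Omega$ and let $\nu$ have rank one. Then $\LL(z,\nu)\le0$. If equality holds, then we have the following.
\begin{enumerate}[(1)]
\item $\ip{iz}\nu=0$.
\item If $\Omega$ is not a Siegel disc, then $\ip{Az}\nu=0$ for all $A\in\mathfrak k$.
\item If $\Omega$ is a Siegel disc, then $\bigl(B(z)^{-1}\nu\,\big|\,Q(z)\nu\bigr)$ is real.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $B=B(z)$, $\zeta=\zeta(z)$, and $z=\sum z_ie_i$. Let $S$ be the sum of the last two terms in \eqref{eq:L}. We first show that
\begin{equation}\label{eq:S}
 NS\le g\ip{(2-D(z,z))\nu}\nu-4g\bigl(\im(z|\nu)\bigr)^2.
\end{equation}
Both sides are homogeneous of degree two in $\nu$, so we may assume $N(z,\nu)=1$. Then $e=B^{1/2}\nu$ is a minimal tripotent.

By Fact~\ref{fact:jordan}(2), the derivative of $B$ in the direction $\zeta$ is $-2D(\zeta,\zeta)B$, and $B$ commutes with $D(\zeta,\zeta)$ and $Q(\zeta)$. The subgradients of $\|\cdot\|_1$ at $e$ are the $\xi$ with $\|\xi\|\le1$ and $\ip\xi e=1$. Therefore \eqref{eq:psi} gives, for one such $\xi$,
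\begin{equation}\label{eq:S2}
 \frac S{2g}=-\ip{D(\zeta,\zeta)e}e+\ip{B^{-1}e}\xi+\ip{Q(\zeta)e}\xi.
\end{equation}
Put $c_i=(1-z_i^2)^{-1}$, $c_0=1$, and $y=\sum(c_i^2-1)^{1/2}e_i$. Then $B^{-2}=1+D(y,y)+Q(y)^2$. Since $B^{-1}e$ has rank one, \eqref{eq:amgm} yields
\begin{equation}\label{eq:first}
 \ip{B^{-1}e}\xi\le|B^{-1}e|\le1+\tfrac12\ip{D(y,y)e}e.
\end{equation}
We also have $(\zeta|e)=(B^{1/2}\zeta|\nu)=(z|\nu)$, so \eqref{eq:amgm2} yields
\begin{equation}\label{eq:second}
 \ip{Q(\zeta)e}\xi\le\tfrac12\ip{D(\zeta,\zeta)e}e-2\bigl(\im(z|\nu)\bigr)^2.
\end{equation}
The coefficients of $\zeta$ satisfy $\zeta_i^2=c_i^2-c_i$. Hence
\[
 2+D(y,y)-D(\zeta,\zeta)=B^{-1}(2-D(z,z)),
\]
as both sides act on $V_{ij}$ by $c_i+c_j$. Substituting \eqref{eq:first} and \eqref{eq:second} into \eqref{eq:S2} now proves \eqref{eq:S}.

\smallskip
We next estimate the Laplacian. For this we rescale so that $|\nu|=1$, which makes $\nu$ a minimal tripotent. Write $z=\lambda\nu+x+x_0$ with $x\in V_1(\nu)$ and $x_0\in V_0(\nu)$, and put
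\[
 u=|\lambda|^2,\qquad s=|x|,\qquad \sigma=|Q(x)\nu|\le s^2/2.
\]
By \eqref{eq:peirce}, the function $F=N^2$ is
\begin{equation}\label{eq:F}
 F=1-(D(\nu,\nu)z|z)+|Q(z)\nu|^2=(1-u)^2-(1-u)s^2+\sigma^2.
\end{equation}
The map $z\mapsto Q(z)\nu$ is holomorphic, with derivative $\lambda D(\nu,\nu)+D(x,\nu)$. The first summand preserves each $V_k(\nu)$, and the second maps $V_k(\nu)$ to $V_{k-1}(\nu)$, so they are orthogonal in the Hilbert--Schmidt product. Since $\tr D(\nu,\nu)=g$ and $\|D(\nu,\nu)\|_\HS^2=g+2$, we get
\begin{equation}\label{eq:lap}
 \tfrac12\Delta F=-2g+2(g+2)u+2\|D(x,\nu)\|_\HS^2.
\end{equation}
We bound $|\nabla F|$ from below by its radial components in the variables $\lambda$ and $x$. As $\sigma$ is homogeneous of degree two in $x$, \eqref{eq:F} gives
\begin{align*}
 \tfrac14|\nabla F|^2&\ge u(2-2u-s^2)^2+\Bigl((1-u)s-\frac{2\sigma^2}s\Bigr)^2\\
 &=(4u+s^2)F+(s^4-4\sigma^2)\Bigl(1-\frac{\sigma^2}{s^2}\Bigr),
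\end{align*}
where the quotients are read as zero if $s=0$. We have $0<F\le1$ and $s^2\le\ip{D(z,z)\nu}\nu<2$, so $\sigma^2/s^2<1/2$. Hence
\begin{equation}\label{eq:grad}
 \frac{|\nabla F|^2}{4F}\ge4u+s^2+\tfrac12(s^4-4\sigma^2).
\end{equation}
Finally, $N\Delta N=\frac12\Delta F-|\nabla F|^2/(4F)$, and the right side of \eqref{eq:S} equals $g(2-2u-s^2)-4g(\im\lambda)^2$. When we combine \eqref{eq:S}, \eqref{eq:lap}, and \eqref{eq:grad}, the constants and the terms in $u$ cancel. We are left with
\begin{equation}\label{eq:final}
 N\LL\le-\kappa(x)-4g(\im\lambda)^2\le0.
\end{equation}

\smallskip
Suppose now that $\LL=0$. Then $\lambda$ is real, which is (1). If $\Omega$ is not a Siegel disc, then also $x=0$. So $z$ is orthogonal to $\mathfrak k\nu$ by Fact~\ref{fact:jordan}(4), which is (2).

For a Siegel disc, both $B^{-1}e$ and $Q(\zeta)e=\zeta\bar e\zeta$ have rank at most one. Their Hermitian product is the number in (3), so we may assume that both are nonzero. Let $f,f'$ be the corresponding unit vectors. Equality in \eqref{eq:first} and \eqref{eq:second}, together with \eqref{eq:amgm}, gives $\ip f\xi=\ip{f'}\xi=1$. By Fact~\ref{fact:jordan}(3), $Q(\xi)$ fixes $f$ and $f'$. Thus
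\[
 (f|f')=(Q(\xi)f|f')=(Q(\xi)f'|f)=(f'|f),
\]
which proves (3).
\end{proof}

An arbitrary covector reduces to covectors of rank one. Given $(z,\nu)$, apply $B(z)^{-1/2}$ to the nonzero terms of a spectral decomposition of $B(z)^{1/2}\nu$. We obtain elements $\nu_j$ of rank one with
\begin{equation}\label{eq:pieces}
 \nu=\sum_j\nu_j,\qquad N(z,\nu)=\sum_jN(z,\nu_j).
\end{equation}
We call them the \emph{pieces} of $\nu$ at $z$.

\section{Translations of centered sets}

For $v>0$ put
\[
 J(v)=\inf\{\Per(E):v\le\vol(E)<\infty\},
\]
and put $J(v)=I(v)=0$ for $v\le0$. A \emph{minimizer} is a set $E$ of finite positive volume with $\Per(E)=J(\vol E)$. We write $U_t$ for the Bergman ball of radius $t$ about the origin. The first lemma is the usual truncation argument.

\begin{lemma}\label{lem:bounded}
Every minimizer is bounded.
\end{lemma}

\begin{proof}
Let $E$ be a minimizer and put $u(t)=\vol(E\setminus U_t)$. Fix a smooth compactly supported vector field with nonzero flux through $\partial^*E$. For large $t$, its flow restores the volume lost in passing to $E\cap U_t$, at a cost of at most $Cu(t)$ in perimeter. Thus $\Per(E)\le\Per(E\cap U_t)+Cu(t)$. For almost every $t$, the coarea formula gives
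\[
 \Per(E\cap U_t)+\Per(E\setminus U_t)\le\Per(E)+C|u'(t)|.
\]
By Fact~\ref{fact:rough}(1), it follows that $cu^{(n-1)/n}\le C|u'|+Cu$. As $u\to0$, the derivative of $u^{1/n}$ is bounded above by a negative constant for almost all large $t$ with $u(t)>0$. Hence $u$ vanishes for large $t$.
\end{proof}

For a bounded set $F$ of positive volume, put $\beta(F)=\int_F\zeta\d\vol$. We say that $F$ is \emph{centered} if $\beta(F)=0$.

\begin{lemma}\label{lem:center}
Some $G$-translate of $F$ is centered. The differential of $b\mapsto\beta(\exp(X_b)F)$ at $b=0$ is symmetric and at least $\vol(F)$ times the identity.
\end{lemma}

\begin{proof}
The function $\varphi(z)=\ip{\zeta(z)}z=\sum z_i^2/(1-z_i^2)$ is smooth and proper on $\Omega$. It satisfies
\[
 X_b\varphi=\ip{(1-Q(z))\nabla\varphi}b=2\ip\zeta b.
\]
So $\gamma\mapsto\int_{\gamma F}\varphi\d\vol$ attains its minimum on $G$, and at a minimum $\gamma F$ is centered. By Fact~\ref{fact:jordan}(6), the differential in question is $\int_FB(z)^{-1}(1-Q(z)^2)\d\vol$. The integrand is at least the identity by Fact~\ref{fact:jordan}(2).
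\end{proof}

\begin{proposition}\label{prop:deform}
Let $F$ be a bounded centered set of finite perimeter. There are a real orthonormal basis $a_1,\dots,a_n$ of $V$ and smooth families of smooth embeddings $\Psi_{i,t}$, defined for small $t$ on any given bounded open set containing $\overline F$, with the following properties.
\begin{enumerate}[(1)]
\item Each $\Psi_{i,t}(F)$ is centered and has the same volume as $F$.
\item $\Psi_{i,0}=\id$, and the velocity at $t=0$ is $a_i+X_{b_F(a_i)}$. Here $b_F:V\to V$ is real linear and depends continuously on $\mathbf 1_F\in L^1$, for $F$ in a fixed bounded region.
\item With $t$ tending to zero through the values $1/k$,
\[
 \limsup_{t\to0}\frac1{t^2}\sum_{i,\pm}\bigl(\Per(\Psi_{i,\pm t}F)-\Per(F)\bigr)\le0.
\]
If equality holds, then at almost every $z\in\partial^*F$ the pieces of $\nu_F$ satisfy $\LL(z,\nu_j)=0$.
\end{enumerate}
The derivatives of $\Psi_{i,t}(z)$ in $(t,z)$ at $t=0$ are bounded uniformly over sets $F$ of a fixed volume in a fixed bounded region.
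\end{proposition}

\begin{proof}
For a unit vector $a$, set
\[
 T_{a,t}(z)=z+ta-\frac{t^2}{2n}\nabla\psi(z).
\]
Since $\dv(m\nabla\psi)=\Delta m$, its Jacobian with respect to $\vol$ is
\begin{equation}\label{eq:jac}
 j_{a,t}=1+t\ip{\nabla\psi}a+\frac{t^2}{2m}\Bigl(\partial_a^2m-\frac{|a|^2}n\Delta m\Bigr)+O(t^3).
\end{equation}
Integrate this over $F$. The linear term vanishes because $F$ is centered. The quadratic term is a quadratic form in $a$ of trace zero, so it vanishes on each vector of some orthonormal basis $a_1,\dots,a_n$. For this basis, $\vol(T_{a_i,t}F)=\vol(F)+O(t^3)$.

The density $m$ is radially nondecreasing, so the derivative of $\vol(\rho F)$ at $\rho=1$ is at least $n\vol(F)$. By the implicit function theorem, a dilation by a smooth factor $\rho_i(t)=1+O(t^3)$ restores the volume exactly. By Lemma~\ref{lem:center} and the same theorem, there is a smooth $b_i(t)$ with $b_i(0)=0$ for which
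\[
 \Psi_{i,t}=\exp(X_{b_i(t)})\circ\bigl(\rho_i(t)T_{a_i,t}\bigr)
\]
takes $F$ to a centered set. Let $b_F(a)$ be the unique $b$ for which $a+X_b$ does not change $\beta(F)$ to first order. This gives (1), (2), and the uniform bounds.

It remains to prove (3). We have $\Per(\Psi_{i,t}F)=\Per(T_{a_i,t}F)+O(t^3)$, and
\begin{equation}\label{eq:change}
 \Per(T_{a,t}F)=\int_{\partial^*F}j_{a,t}\,N(T_{a,t}z,A_t\nu_F)\,m\d\mathcal H^{n-1},
\end{equation}
where $A_t=\bigl(1-\frac{t^2}{2n}\nabla^2\psi\bigr)^{-1}$. Define
\[
 q_t(z,\nu)=\frac1{t^2}\sum_{i,\pm}\bigl(j_{a_i,\pm t}\,N(T_{a_i,\pm t}z,A_t\nu)-N(z,\nu)\bigr).
\]
First let $\nu$ have rank one. The function $N$ is continuous, and convex in its second variable, so its directional derivatives are upper semicontinuous. Therefore
\[
 N(T_{a,t}z,A_t\nu)\le N(T_{a,t}z,\nu)+\frac{t^2}{2n}N'\bigl(z,\nu;(\nabla^2\psi)\nu\bigr)+o(t^2).
\]
Now expand the smooth function $N(\cdot,\nu)$ and sum the $2n$ terms. The motion of the base point contributes $\Delta N-\ip{\nabla\psi}{\nabla N}$. The linear term of \eqref{eq:jac} contributes $2\ip{\nabla\psi}{\nabla N}$, and its quadratic terms sum to zero. Thus $\limsup q_t(z,\nu)\le\LL(z,\nu)$. Since $N$ is Lipschitz in $\nu$, the same expansion gives $q_t(z,\nu)\le C|\nu|$, uniformly for $z$ in a bounded set.

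For general $\nu$, \eqref{eq:pieces} and the triangle inequality give $q_t(z,\nu)\le\sum_jq_t(z,\nu_j)$. So $q_t(z,\nu_F)$ is uniformly bounded above, and
\[
 \limsup_{t\to0}q_t(z,\nu_F)\le\sum_j\LL(z,\nu_j)\le0
\]
by Proposition~\ref{prop:pointwise}. Both assertions of (3) follow from \eqref{eq:change} and Fatou's lemma.
\end{proof}

\begin{corollary}\label{cor:sym}
Let $E$ be a centered minimizer. Then $\LL(z,\nu_j)=0$ for the pieces of $\nu_E$ at almost every $z\in\partial^*E$. The set $E$ is invariant under $z\mapsto e^{i\theta}z$. If $\Omega$ is not a Siegel disc, it is invariant under $K$.
\end{corollary}

\begin{proof}
Minimality forces equality in Proposition~\ref{prop:deform}(3). By Proposition~\ref{prop:pointwise}, the field $iz$ is then tangent to $E$. Outside the Siegel case, so is every field in $\mathfrak k$.
\end{proof}

\section{Rigidity of minimizers}

We now show that on a minimizer, each translation can be cancelled to first order by an automorphism.

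\begin{proposition}\label{prop:tangent}
Let $E$ be a centered minimizer. For every $a\in V$, the field $Y_a=a+X_{b_E(a)}$ is tangent to $E$.
\end{proposition}

\begin{proof}
Fix a real odd polynomial $\chi$ on $V$, and put $\Theta(F)=\int_F\chi\d z$. By Corollary~\ref{cor:sym}, $\Theta$ vanishes on every centered minimizer.

Choose $\rho<1$ with $\overline E\subset\rho\Omega$. Let $\|\cdot\|_H$ be the norm of the Sobolev space $H^k(\rho\Omega;V)$, where $k>n/2+1$ is an integer. This space embeds compactly in $C^1$, and composition on the left with a smooth map acts smoothly on it. Fix a small $\delta>0$, and let $\mathcal C$ be the set of maps $\Phi$ such that $\|\Phi-\id\|_H\le\delta$ and $\Phi(E)$ is centered and has volume $\vol(E)$. Its members are $C^1$ embeddings into a fixed bounded region. The set $\mathcal C$ is weakly compact, and $\Per(\Phi E)$ and $\Theta(\Phi E)$ are weakly continuous on it. So for each $\varepsilon>0$, the functional
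\[
 \mathcal E_\varepsilon(\Phi)=\Per(\Phi E)+\varepsilon\bigl(\|\Phi-\id\|_H^4-\Theta(\Phi E)^2\bigr)
\]
attains its minimum on $\mathcal C$ at some $\Phi_\varepsilon$. Put $F_\varepsilon=\Phi_\varepsilon E$.

We have $\mathcal E_\varepsilon(\id)=\Per(E)\le\Per(F_\varepsilon)$. It follows that
\[
 \|\Phi_\varepsilon-\id\|_H^4\le\Theta(F_\varepsilon)^2,\qquad
 \Per(F_\varepsilon)\le\Per(E)+O(\varepsilon).
\]
By the second inequality, every $C^1$ limit point of the $\Phi_\varepsilon$ as $\varepsilon\to0$ takes $E$ to a centered minimizer. Hence $\Theta(F_\varepsilon)\to0$. By the first, $\|\Phi_\varepsilon-\id\|_H\to0$.

Apply Proposition~\ref{prop:deform} to $F_\varepsilon$. For small $\varepsilon$ and $t$, the maps $\Psi_{i,t}\circ\Phi_\varepsilon$ belong to $\mathcal C$. The minimality of $\Phi_\varepsilon$ and part (3) of that proposition give
\begin{equation}\label{eq:pen}
 \sum_i\frac{\mathrm d^2}{\mathrm dt^2}\Big|_{t=0}\Theta(\Psi_{i,t}F_\varepsilon)^2
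 \le\sum_i\frac{\mathrm d^2}{\mathrm dt^2}\Big|_{t=0}\|\Psi_{i,t}\circ\Phi_\varepsilon-\id\|_H^4.
\end{equation}
By the uniform bounds on $\Psi_{i,t}$, the right side is $O(\|\Phi_\varepsilon-\id\|_H^2)$. The left side is
\[
 2\sum_i\Bigl(\int_{F_\varepsilon}\dv\bigl(\chi\,(a_i+X_{b_{F_\varepsilon}(a_i)})\bigr)\d z\Bigr)^2+O(|\Theta(F_\varepsilon)|).
\]
The sum of squares does not depend on the orthonormal basis. Letting $\varepsilon\to0$ in \eqref{eq:pen}, we obtain
\begin{equation}\label{eq:moments}
 \int_E\dv(\chi Y_a)\d z=0\qquad\text{for all }a\in V.
\end{equation}
Identity \eqref{eq:moments} also holds for even $\chi$, since $E=-E$ and $\dv(\chi Y_a)$ is then odd. So all polynomial moments of the compactly supported measure $\ip{Y_a}{\nu_E}\mathcal H^{n-1}|_{\partial^*E}$ vanish, and the measure is zero.
\end{proof}

\begin{proposition}\label{prop:ball}
Every minimizer is a Kobayashi ball.
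\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:bounded} and \ref{lem:center}, we may assume that the minimizer $E$ is bounded and centered. No nonzero constant field is tangent to $E$. By Proposition~\ref{prop:tangent}, the map $b_E$ is therefore injective, and hence bijective. So for each $b\in V$ there is a unique $Tb\in V$ such that
\begin{equation}\label{eq:Z}
 Z_b(z)=Tb-Q(z)b\quad\text{is tangent to }E.
\end{equation}
The map $T$ is real linear. By uniqueness, it commutes with every element of $K$ that preserves $E$. In particular it is complex linear.

\smallskip
We first treat the case where $E$ is $K$-invariant. The argument will use only \eqref{eq:Z} and the fact that $E$ has positive measure and compact support $\Sigma\subset V$. By Schur's lemma, $T$ is a scalar $\tau$. Choose $z=\sum z_ie_i\in\Sigma$ of largest spectral norm, and put $\rho=z_1$. For $\omega\in\C$, the flow of $Z_{\omega e_1}$ through $z$ changes only the coefficient of $e_1$, with initial velocity $\tau\omega-\bar\omega\rho^2$. The modulus of this coefficient is at most $\rho$ at both positive and negative times. Hence $\re(\tau\omega-\bar\omega\rho^2)=0$ for all $\omega$, which means $\tau=\rho^2$.

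The operator $\rho^2-Q(z)$ is invertible for $z\in\rho\Omega$. So the fields $Z_b$ span the tangent space at each point of $\rho\Omega$, and $\mathbf 1_E$ is constant there. As $\Sigma\subseteq\rho\overline\Omega$, we conclude that $E=\rho\Omega$.

\smallskip
By Corollary~\ref{cor:sym}, only the Siegel discs remain. Here $K_\C$ consists of the maps $\ell(z)=MzM^{\mathsf T}$ with $M\in\mathrm{GL}_r(\C)$. We claim that $E=\ell(\Omega)$ for such an $\ell$.

If $Tb=0$, then the holomorphic fields $Q(z)b$ and $iQ(z)b$ are both tangent to $E$. The complex flow through any point of $\Sigma$ is then a bounded entire curve, and so it is constant. Thus $Q(z)b=0$ on a set of positive measure, and $b=0$. This shows that $T$ is invertible.

Up to sign, the brackets $[Z_b,Z_c]$ and $[Z_{ib},Z_c]$ are the linear fields
\[
 D(Tb,c)-D(Tc,b)\qquad\text{and}\qquad iD(Tb,c)+iD(Tc,b).
\]
So the tangent fields in $\mathfrak k_\C$ span $\mathfrak k_\C$ over $\C$. The stabilizer of $E$ in $\mathrm{GL}_r(\C)$ therefore has real dimension at least $r^2$. It is compact, because $E$ is bounded and has positive measure. Hence it is a conjugate of $\mathrm U(r)$, and $\ell^{-1}E$ is $K$-invariant for some $\ell\in K_\C$. The fields $\ell^{-1}Tb-Q(z)\ell^*b$ are tangent to $\ell^{-1}E$, so the previous case applies to this set. After rescaling $\ell$, the claim follows.

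It remains to show that $M$ is a multiple of a unitary matrix. Let $u,u'\in\C^r$ be orthonormal, and put
\[
 y=Mu,\qquad y'=Mu',\qquad w=(M^*)^{-1}u.
\]
Then $w^*y=1$ and $w^*y'=0$. For complex $t$ with $|t|<1$, the matrix $z_t=yy^{\mathsf T}+ty'y'^{\mathsf T}$ is a smooth point of $\partial E$, with outer normal in the direction $\nu=ww^{\mathsf T}$. We have $Q(z_t)\nu=yy^{\mathsf T}$, and so
\[
 \bigl(B(z_t)^{-1}\nu\,\big|\,Q(z_t)\nu\bigr)=f(t)^2,\qquad
 f(t)=y^*(1-z_tz_t^*)^{-1}w.
\]
By Corollary~\ref{cor:sym} and Proposition~\ref{prop:pointwise}(3), the product on the left is real at almost every smooth boundary point. By continuity it is real at all of them. Since $f(0)=(1-|y|^4)^{-1}>0$, the function $f$ is real near zero. With $h=y^*y'$, expansion of the inverse gives
\[
 f(t)=f(0)+f(0)^2\bigl(th^2+|y|^4\,\bar t\,\bar h^2\bigr)+O(|t|^2).
\]
The imaginary part of the linear term is $f(0)\im(th^2)$, so $h=0$. Thus $M$ preserves orthogonality. It is therefore a multiple of a unitary matrix, and $E$ is a ball about the origin.
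\end{proof}

\section{Proof of the main theorem}

To use Proposition~\ref{prop:ball} we need a supply of minimizers. They come from the concentration-compactness method \cite{Lions}.

The function $J$ is nondecreasing and $J\le I$. Taking the union of one set with a distant translate of another shows that $J(v+w-\varepsilon)\le J(v)+J(w)$ for all $\varepsilon>0$. In particular $J(v)-J(v-\varepsilon)\le I(2\varepsilon)$. Hence $J$ is continuous and subadditive.

\begin{lemma}\label{lem:exist}
For every $v_0>0$ there is $\theta\in(0,1]$ with the following property. For each $v\in(0,v_0]$ there is a minimizer $E$ of volume $w\ge\theta v$ such that
\begin{equation}\label{eq:split}
 J(v)\ge\Per(E)+J(v-w).
\end{equation}
\end{lemma}

\begin{proof}
Take $E_k$ with $v\le\vol(E_k)<\infty$ and $\Per(E_k)\to J(v)$. We may assume $\Per(E_k)\le Cv^{(n-1)/n}$, where $C$ depends on $v_0$. By Fact~\ref{fact:rough}, the volumes are bounded, and after applying elements of $G$ we have $\vol(E_k\cap U_1)\ge\theta v$. A subsequence converges in $L^1_{\mathrm{loc}}$ to a set $E$ of finite volume $w\ge\theta v$.

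Fix $L>0$. By the coarea formula there are $t_k\in(L,L+1)$ with
\[
 \Per(E_k)\ge\Per(E_k;U_L)+\Per(E_k\setminus U_{t_k})-C\vol\bigl(E_k\cap(U_{L+1}\setminus U_L)\bigr),
\]
where $\Per(\,\cdot\,;U_L)$ is the perimeter inside $U_L$. Moreover $\liminf\vol(E_k\setminus U_{t_k})\ge v-w$. Letting first $k$ and then $L$ tend to infinity proves \eqref{eq:split}.

If $w\ge v$, it follows that $\Per(E)\le J(v)\le J(w)$. If $w<v$, subadditivity gives $\Per(E)\le J(v)-J(v-w)\le J(w)$. In both cases $E$ is a minimizer.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $v_0>0$, and let $\lambda\le1$ be the infimum of $J/I$ on $(0,v_0]$. Given $v\in(0,v_0]$, take $E$ and $w$ from Lemma~\ref{lem:exist}. By Proposition~\ref{prop:ball}, $\Per(E)=I(w)$. The function $I$ is increasing and $I(v)/v$ is decreasing. Therefore $I(w)+I(v-w)\ge I(v)$ and $I(w)\ge\theta I(v)$, and \eqref{eq:split} gives
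\[
 J(v)\ge I(w)+\lambda I(v-w)\ge\bigl(\lambda+(1-\lambda)\theta\bigr)I(v).
\]
Taking the infimum over $v$ forces $\lambda=1$. As $v_0$ is arbitrary, $J=I$, which proves \eqref{eq:main}.

Balls attain equality. Conversely, any set attaining equality is a minimizer, and so it is a ball by Proposition~\ref{prop:ball}.
\end{proof}

\section{Applications}

\subsection{Parallel volume and product sets}
Let $E_R$ denote the closed Kobayashi $R$-neighborhood of $E$.

\begin{corollary}\label{cor:parallel}
Let $\Omega$ be admissible, and let $E\subset\Omega$ be compact with $\vol(E)=\vol(\Ball_S)$, where $S>0$. Then $\vol(E_R)\ge\vol(\Ball_{S+R})$ for all $R>0$.
\end{corollary}

\begin{proof}
The Kobayashi distance $f$ from $E$ satisfies $N(z,\nabla f)\le1$ almost everywhere. Put $v(t)=\vol(E_t)$. The coarea formula and Theorem~\ref{thm:main} give
\[
 v(R)\ge v(0)+\int_0^R\Per(E_t)\d t\ge v(0)+\int_0^RI(v(t))\d t.
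\]
The function $\sinh^n(S+t)$ satisfies the corresponding equation with the same initial value. Since $I$ is increasing and locally Lipschitz on $(0,\infty)$, the comparison principle gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:group}]
We reverse the argument of \cite[Section~9.1]{JT}. Invariance of the metric gives $XY=\pi^{-1}((\pi X)_R)$, and clearly $\vol(\pi X)\ge\mu_G(X)$. Write $\mu_G(X)=\sinh^nS$. By Corollary~\ref{cor:parallel},
\[
 \mu_G(XY)^{1/n}\ge\sinh(S+R)=\sinh S\cosh R+\sinh R\cosh S.
\]
This is the stated inequality. Equality holds for $X=\pi^{-1}(\Ball_S)$.
\end{proof}

\subsection{Reducible domains}
On a product, the Kobayashi norm is the maximum of the norms of the factors, and the product volume again satisfies \eqref{eq:ballvol}. The inequality passes to products by an entropy argument familiar from edge isoperimetric inequalities; compare \cite{BL}.

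\begin{corollary}\label{cor:product}
Inequality \eqref{eq:main} holds on every finite product of admissible domains, with equality for Kobayashi balls.
\end{corollary}

\begin{proof}
By induction it is enough to treat $\Omega_1\times\Omega_2$, where \eqref{eq:main} holds on both factors. Let $n_1,n_2$ be their real dimensions. By truncation we may assume that $E$ is bounded. Put $v=\vol(E)$, and let $v_1(y)$ and $v_2(x)$ be the volumes of the slices of $E$ through $(x,y)$ parallel to $\Omega_1$ and $\Omega_2$. Let $s_i$ be the average of $\log v_i$ over $E$. By Jensen's inequality,
\[
 s_1+s_2\le\log\Bigl(\frac1v\int_Ev_1v_2\d\vol\Bigr)\le\log v.
\]
The function $k(s)=(1+e^{-2s})^{1/2}$ is convex and decreasing, and $I(v)=nv\,k(n^{-1}\log v)$. The dual norm on the product is the sum of the two dual norms, so $\Per(E)$ is the sum of the integrated perimeters of the two families of slices. Applying \eqref{eq:main} to the slices and using convexity twice, we get
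\[
 \frac{\Per(E)}v\ge n_1k\Bigl(\frac{s_1}{n_1}\Bigr)+n_2k\Bigl(\frac{s_2}{n_2}\Bigr)
 \ge nk\Bigl(\frac{s_1+s_2}n\Bigr)\ge\frac{I(v)}v.\qedhere
\]
\end{proof}

\subsection{A Sobolev inequality}
In \cite[Section~9.2]{JT}, the Euclidean bound and the Cheeger bound are combined by taking their maximum. For the Kobayashi metric their squares add.

\begin{corollary}
Let $\Omega$ be a finite product of admissible domains. Every real $f\in C_c^\infty(\Omega)$ satisfies
\[
 \Bigl(\int_\Omega N(z,\nabla f)\d\vol\Bigr)^2\ge n^2\Bigl(\|f\|_{L^1}^2+\|f\|_{L^{n/(n-1)}}^2\Bigr).
\]
Neither coefficient can be increased, even if the other term is omitted.
\end{corollary}

\begin{proof}
Put $v(t)=\vol\{|f|>t\}$. By the coarea formula, Corollary~\ref{cor:product}, and the triangle inequality in $\R^2$, the integral on the left is at least
\[
 n\int_0^\infty\bigl(v^2+v^{2(n-1)/n}\bigr)^{1/2}\d t
 \ge n\Bigl(\Bigl(\int_0^\infty v\d t\Bigr)^2+\Bigl(\int_0^\infty v^{(n-1)/n}\d t\Bigr)^2\Bigr)^{1/2}.
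\]
The first integral on the right is $\|f\|_{L^1}$. The second is at least $\|f\|_{L^{n/(n-1)}}$ by Minkowski's inequality. Smooth approximations to the indicator functions of large balls and of small balls show that the two coefficients are optimal.
\end{proof}

\appendix
\section{The Hilbert--Schmidt computation}\label{app}

We prove Lemma~\ref{lem:HS} using the classification in \cite{Loos}. The quartic part of $\kappa(x)$ is nonnegative by Lemma~\ref{lem:peirce}. The group $K$ is transitive on minimal tripotents, so we may choose $e$ freely.

\subsection*{Type AIII}
Let $V$ be the space of $p\times q$ matrices with $p\le q$, so that $g=p+q$, and let $e$ be the matrix unit in position $(1,1)$. An element $x\in V_1(e)$ consists of a part $x'\in\C^{p-1}$ in the first column and a part $x''\in\C^{q-1}$ in the first row. From $D(x,e)w=xe^*w+we^*x$ we get
\[
 \|D(x,e)\|_\HS^2=q|x'|^2+p|x''|^2,\qquad |Q(x)e|=|x'||x''|.
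\]
Therefore
\[
 \kappa(x)=(p-q+1)|x'|^2+(q-p+1)|x''|^2+\tfrac12\bigl(|x'|^2-|x''|^2\bigr)^2.
\]
If $q\le p+1$, this is positive for $x\ne0$. The same holds if $p=1$, since $x'$ is then absent. If $2\le p\le q-2$, it is negative for $x''=0$ and small $x'\ne0$. This is why those domains are excluded.

\subsection*{The remaining types}
After removing the usual coincidences in low dimension, we are left with the following cases. Dimensions are complex.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{lcccc}
\toprule
\mathfrak g&g&\mathsf a&V_1(e)&\dim V_0(e)\\
\midrule
\mathfrak{sp}_{2r}(\R),\ r\ge2&r+1&1&\C^{r-1}&\binom r2\\
\mathfrak{so}^*(2k),\ k\ge5&2k-2&4&\C^2\otimes\C^{k-2}&\binom{k-2}2\\
\mathfrak{so}(2,k),\ k\ge5&k&k-2&\C^{k-2}&1\\
\mathfrak e_{6(-14)}&12&6&\Lambda^2\C^5&5\\
\mathfrak e_{7(-25)}&18&8&\C^{16}\ \text{(half-spin)}&10\\
\bottomrule
\end{array}
\]
In each case the stabilizer of $\C e$ in $K$ is irreducible on $V_1(e)$ and on $V_0(e)$. Hence $\|D(x,e)\|_\HS^2=c|x|^2$ for a constant $c$. The operator $D(x,e)$ sends $e$ to $x$, sends $V_1$ to $V_0$, and kills $V_0$. Taking the adjoint of the middle block and summing over orthonormal bases $(x_i)$ of $V_1$ and $(f_j)$ of $V_0$, we find
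\[
 (c-1)\dim V_1=\sum_{i,j}|\{e,x_i,f_j\}|^2.
\]
The Hermitian form $f\mapsto\sum_i|\{e,x_i,f\}|^2$ on $V_0$ is invariant, so it is a multiple of $|f|^2$. When $f$ is a minimal tripotent, the map $x\mapsto\{e,x,f\}$ is an antilinear isometry on $V_1(e)\cap V_1(f)$, which has dimension $\mathsf a$, and it vanishes on the orthogonal complement in $V_1(e)$. So the multiple is $\mathsf a$, and
\[
 c=1+\mathsf a\,\frac{\dim V_0}{\dim V_1}.
\]
The five rows give $c=1+r/2$, $k-2$, $2$, $4$, and $6$ respectively. In every row $g+1-2c=\mathsf a-1$. Hence $\kappa(x)\ge(\mathsf a-1)|x|^2$. Since $\mathsf a=1$ only for the Siegel discs, this completes the proof of Lemma~\ref{lem:HS}.

\end{document}
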